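\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{[\![#1]\!]}
\newcommand{\dv}{\,dh\,d\theta\,dz}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\pf}{\noindent{\sc Proof. }}
\newcommand{\phys}{\medskip\noindent{\bf Physical interpretation. }}

\begin{document}

\title{\bf The influence of three-dimensional convection cells on front propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the speed of a reaction front in a fluid layer stirred by three-dimensional convection cells, such as squares or hexagons, when the amplitude $A$ of the flow is large. For two-dimensional rolls this speed is of order $A^{1/4}$, and computations for square cells had suggested a smaller power of $A$. We prove that there is no power law: for ignition and monostable reactions alike, the speed is of order $\sqrt{\ln A}$. The mechanism is that of a road with fast diffusion. The vertical plumes give the walls of the layer an apparent diffusivity proportional to $\ln A$, with a coefficient given by a resistor network. For KPP reactions we obtain the exact constant from two dispersion relations, one for the road and one for the bulk.
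\end{abstract}

\section{The model}

A layer of fluid heated from below settles into a pattern of convection cells: parallel rolls, squares or hexagons \cite{Ch}. A flame or an autocatalytic reaction crosses such a layer faster than it would cross a fluid at rest. Transport alone does not explain this, since each fluid particle stays in a bounded region. The gain comes from the cooperation of stirring and molecular diffusion.

For rolls, which are two-dimensional, the size of the gain is known. Audoly, Berestycki and Pomeau \cite{ABP} predicted that the speed grows like $A^{1/4}$, where $A$ is the amplitude of the flow. This was proved by Novikov and Ryzhik \cite{NR} for KPP reactions and by Zlato\v s \cite{Z2} in general. For the standard three-dimensional flow with square cells, Ryzhik and Zlato\v s \cite{RZ} showed that the KPP speed is unbounded, without a rate. Computations by Shen, Xin and Zhou \cite{SXZ} then suggested a power of $A$ with exponent close to $0.13$. To our knowledge, the true rate has remained open. The purpose of this paper is to find it.

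Our guide is the model of Berestycki, Roquejoffre and Rossi \cite{BRR}. There, a ``field'' where a population grows exchanges individuals with a ``road'' of large diffusivity $D$ and no growth. The speed is of order $\sqrt D$, and the constant is read from two relations satisfied by exponential solutions. We show that a convection layer builds such a road by itself, with $D$ of order $\ln A$.

Write $x=(x',z)$ for a point of $\Omega=\R^2\times(0,\pi)$. The temperature $u$ solves
\begin{equation}\label{eq}
\begin{cases}
\partial_tu+Av\cdot\nabla u=\Delta u+f(u) & x\in\Omega,\\
\partial_zu=0 & z=0,\pi,
\end{cases}
\end{equation}
where $v$ is the incompressible flow
$$
v(x)=\big(W'(z)\nabla\Phi(x'),\,-W(z)\Delta\Phi(x')\big).
$$
We make two assumptions on it.
\begin{itemize}
\item The profile $W$ is smooth on $[0,\pi]$ and positive in $(0,\pi)$. The points $0$ and $\pi$ are zeros of the same order $m\in\{1,2\}$. This covers stress-free walls ($m=1$) and rigid walls ($m=2$).
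\item The planform $\Phi$ is smooth and periodic with respect to a rectangular lattice $\Gamma$. Its critical points are nondegenerate, no gradient line joins two saddles, and its Hessian at each local extremum is a multiple of the identity.
\end{itemize}
The second assumption holds for {\em squares}, $\Phi=\cos x_1\cos x_2$, and for {\em hexagons}, $\Phi=\cos x_1+2\cos(x_1/2)\cos(\sqrt3x_2/2)$. In both cases all saddles lie on one level, and the Hessians at the extrema are scalar by symmetry. Squares with $W=\sin z$ give the flow of \cite{RZ,SXZ},
$$
v=(-\sin x_1\cos x_2\cos z,\ -\cos x_1\sin x_2\cos z,\ 2\cos x_1\cos x_2\sin z),
$$
and even reflection in $z$ then turns \eqref{eq} into the problem of horizontal propagation in $\R^3$.

The reaction $f\in C^{1,\alpha}([0,1])$ is nonincreasing near $1$. For some $u_*\in[0,1)$, it vanishes on $[0,u_*]\cup\{1\}$ and is positive on $(u_*,1)$. It is of {\em ignition} type if $u_*>0$, {\em monostable} if $u_*=0$, and {\em KPP} if moreover $f(u)\leq f'(0)u$.

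``Periodic'' will always mean $\Gamma$-periodic in $x'$. We write $|T|$ for the area of $\R^2/\Gamma$, $\av\cdot$ for the mean over a period cell of $\Omega$, and
$$
N=\ln A,\qquad L=\Delta-Av\cdot\nabla .
$$
Constants $C$ do not depend on $A$, and $o(1)$ refers to $A\to\infty$.

Let $e\in\R^2$ be a unit vector. A {\em pulsating front} of speed $c$ is a solution $u=U(x'\cdot e-ct,x)$ of \eqref{eq}, with $U$ periodic in $x$, $U(-\infty,\cdot)=1$ and $U(+\infty,\cdot)=0$. We use the following results of \cite{BH,BHN}. There is $c(A,e)>0$ which is the only front speed if $u_*>0$, and the least one if $u_*=0$. It is nondecreasing with respect to $f$, and it is attained by a front that increases in $t$. For $p\in\R^2$, there is a unique number $k_A(p)$ such that
\begin{equation}\label{eig}
L\phi=k_A(p)\phi\ \hbox{ in }\Omega,\qquad\partial_z\phi=0\ \hbox{ on }\partial\Omega,\qquad e^{p\cdot x'}\phi\ \hbox{ periodic},
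\end{equation}
has a positive solution. The function $k_A$ is convex, $k_A(0)=0$, and for KPP reactions
\begin{equation}\label{FG}
c(A,e)=\min_{\lambda>0}\frac{f'(0)+k_A(\lambda e)}{\lambda}.
\end{equation}

The {\em effective diffusivity} is the quadratic form $D_A(e)=\av{|\nabla X|^2}$, where $LX=0$ in $\Omega$, $\partial_zX=0$ on $\partial\Omega$, and $X-e\cdot x'$ is periodic. Finally, let $\I$ be the space of {\em first integrals}, that is, periodic $H^1$ functions $w$ with $v\cdot\nabla w=0$. For $k\geq0$, set
\begin{equation}\label{Lambda}
\Lambda(k)=\inf\big\{\av{|\nabla w|^2+kw^2}\ :\ w\in\I,\ w=1\hbox{ on }\{z=0\}\big\}.
\end{equation}

\begin{theorem}\label{main}
There is a positive definite quadratic form $\kappa$, which depends only on $\Phi$ and is given by \eqref{network}, such that the following holds uniformly in $e$.

\medskip\noindent
(i). The effective diffusivity. We have $\displaystyle\lim_{A\to\infty}D_A(e)/\ln A=\kappa(e)$. For square cells, $\kappa(e)=2/\pi$.

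\medskip\noindent
(ii). The order of the speed. For every ignition or monostable reaction, there is $C>0$ such that, for large $A$,
$$
C^{-1}\sqrt{\ln A}\leq c(A,e)\leq C\sqrt{\ln A}.
$$

\noindent
(iii). The KPP speed. If $f$ is a KPP reaction, then
$$
\lim_{A\to\infty}\frac{c(A,e)}{\sqrt{\ln A}}=\sqrt{\kappa(e)}\ \min_{k>0}\frac{f'(0)+k}{\sqrt{\Lambda(k)}}\in(0,+\infty).
$$
\end{theorem}

Part (ii) does not follow from part (i) by a general principle: the speed is comparable to $\sqrt{D_A}$ in two dimensions, but not always in three \cite{Z2}. The apparent exponent of $\sqrt{\ln A}$ is $1/(2\ln A)$, which is about $0.13$ for $A$ near $50$. This may explain the observation in \cite{SXZ}.

Several ideas used below have precedents. First integrals govern large-drift limits in \cite{BHN2,RZ,Z1}; the formula for $\lim c/A$ in \cite{Z1} only gives $c=o(A)$ here. Test functions for the effective diffusivity go back to \cite{FP}, and resistor networks appear in high-contrast media \cite{BP}. For planar cellular flows, a tracer is known to move only while it is near the separatrices \cite{HKP}, and Tzella and Vanneste \cite{TV} formally derived a dispersion relation of the type found in Section \ref{sec:exp}. In our setting the road has a different origin. It is created by the vertical lines above the extrema of $\Phi$.

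\section{The network of plumes}

We call {\em nodes} the local extrema of $\Phi$, and {\em plumes} the vertical lines above them. Sums over nodes are taken modulo $\Gamma$.

Let $n$ be a node, with $D^2\Phi(n)=\alpha_n\mathrm{Id}$. There is no resonance, so Sternberg's theorem \cite{St} gives a smooth chart $\xi$, tangent to the identity at $n$, in which the vector field $\nabla\Phi$ reads $\alpha_n\xi$. Let $\theta$ be the polar angle of $\xi$, let $J(\xi)d\xi$ be the area element, and put $h=J(\xi)|\xi|^2$. Then $(\sqrt h,\theta)$ are the polar coordinates of another smooth chart tangent to the identity. We use it for $h<h_0$, with $h_0$ so small that the charts are disjoint and each fits in a period cell. We choose the charts periodically. For squares, the chart at the origin is $(\sin x_1,\sin x_2)$.

The gradient lines of $\Phi$ are the rays $\theta=$ const, and
\begin{equation}\label{form}
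\partial_1\Phi\,dx_2-\partial_2\Phi\,dx_1=\alpha_nh\,d\theta .
\end{equation}
Take the exterior derivative of \eqref{form}, and also its exterior product with $dF$. This yields the exact formula
\begin{equation}\label{B}
v\cdot\nabla F\,dx=-\alpha_n\B F\dv,\qquad \B=W(z)\partial_z-hW'(z)\partial_h .
\end{equation}
The field $\B$ is divergence free in $(h,z)$. Moreover, $dx$ is comparable to $dh\,d\theta\,dz$, and
\begin{equation}\label{metric}
|\nabla F|^2dx=\big(1+O(\sqrt h)\big)\Big(2hF_h^2+\frac{F_\theta^2}{2h}+\frac{F_z^2}2\Big)\dv .
\end{equation}

The gradient flow of $\Phi$ is Morse--Smale, and its phase portrait is classical (see \cite{EHZ}). Remove from the plane the critical points and the four separatrices of each saddle. What remains is a union of bounded open sets, finitely many modulo $\Gamma$, which we call {\em petals}. A petal $P$ is filled by gradient lines joining two nodes $n$ and $\tilde n$. These lines form an open arc of rays $\theta$ at $n$ and an open arc of rays $\tilde\theta$ at $\tilde n$, and $\theta\mapsto\tilde\theta$ is a diffeomorphism. At each end of the arc, the lines converge to a broken line through a saddle. We denote these two saddles by $s_P$ and $\tilde s_P$. Any two nodes are linked by a finite chain of petals.

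For $q\in\R^2$, let $\mathcal Y_q$ be the set of families of functions $y_n\in H^1(\mathbb S^1)$, one for each node, such that
$$
y_n(\theta)=y_{\tilde n}(\tilde\theta)\ \hbox{ in each petal},\qquad y_{n+\gamma}=y_n+q\cdot\gamma\ \hbox{ for }\gamma\in\Gamma .
$$
We define
\begin{equation}\label{kappa}
\kappa(q)=\min_{\mathcal Y_q}\ \frac1{2|T|}\sum_n\int_0^{2\pi}y_n'(\theta)^2d\theta .
\end{equation}
By continuity, such a family takes a single value $Y_s$ on the four separatrices of a saddle $s$. In a petal, set $g=|d\tilde\theta/d\theta|$ and $d\vartheta=g\,d\theta/(1+g)$. The two ends of the petal together contribute $\int(dy/d\vartheta)^2d\vartheta$ to the sum, so the best $y$ is affine in $\vartheta$. Hence
\begin{equation}\label{network}
\kappa(q)=\min\ \frac1{2|T|}\sum_{P\bmod\Gamma}\frac{(Y_{s_P}-Y_{\tilde s_P})^2}{\varrho_P},\qquad \varrho_P=\int\frac{g}{1+g}\,d\theta,
\end{equation}
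the minimum being over all values with $Y_{s+\gamma}=Y_s+q\cdot\gamma$. Thus $\kappa$ is a quadratic form. If $\kappa(q)=0$, then all the $y_n$ equal the same constant, and $q=0$.

For squares, the separatrices are the diagonals and $g=1$ by symmetry, so that $\varrho_P=\pi/4$. The network is a square grid of mesh $\pi$, and $Y_s=q\cdot s$ is optimal. This gives $\kappa(q)=2|q|^2/\pi$.

We now turn a nearly optimal family into a function on $\Omega$. Three scales, all close to $1/A$, will be used:
$$
h_1=A^{-1}N^{-1/4},\qquad h_2=A^{-1}N^{-1/8},\qquad h_3=A^{-1}N^{-1/16}.
$$

\begin{lemma}\label{test}
Let $e$ be a unit vector and $\delta>0$. There is a smooth family $(y_n)\in\mathcal Y_e$ whose cost in \eqref{kappa} is at most $\kappa(e)+\delta$, and there are Lipschitz functions $Y_A(x')$, locally bounded uniformly in $A$, with $Y_A-e\cdot x'$ periodic, such that:

\noindent (a) $|\nabla Y_A|\leq C$ outside the charts, and in the chart of $n$
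$$
|\nabla Y_A|^2dx\leq{\bf 1}_{\{h>h_2\}}\Big(\frac{y_n'^2+o(1)}{2h}+\frac C{\sqrt h}\Big)\dv ;
$$
(b) $A\av{|v\cdot\nabla Y_A|}=o(1)$, and $A|\av{Fv\cdot\nabla Y_A}|\leq o(1)\av{|\nabla F|^2}^{1/2}$ for all periodic $F\in H^1$.
\end{lemma}

\pf Start from the minimiser. In each petal, replace the affine function of $\vartheta$ by a smooth one with the same end values, constant near both ends, and of almost the same energy. This defines $(y_n)$. Let $Y(x')$ be the value carried by the gradient line through $x'$. It is locally constant near saddles and separatrices. Hence it is smooth away from the nodes, and $v\cdot\nabla Y=0$.

Let $\bar y_n$ be the mean of $y_n$. Let $b(h)$ equal $0$ for $h\leq h_2$ and $1$ for $h\geq h_3$, and be affine in $\ln h$ in between. Set $Y_A=\bar y_n+b(h)(y_n(\theta)-\bar y_n)$ in the chart of $n$, and $Y_A=Y$ elsewhere. Since $|hb'|\leq16/\ln N$, (a) follows from \eqref{metric}. By \eqref{B},
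$$
v\cdot\nabla Y_A\,dx=\alpha_nW'(z)\,hb'(h)\,(y_n-\bar y_n)\dv .
$$
This density is bounded, is supported in $\{h\leq h_3\}$, and has zero mean in $\theta$. Therefore $\av{|v\cdot\nabla Y_A|}\leq Ch_3$, and an integration by parts in $\theta$ gives
$$
|\av{Fv\cdot\nabla Y_A}|\leq C\sum_n\int_{\{h<h_3\}}|F_\theta|\dv\leq Ch_3\av{|\nabla F|^2}^{1/2}.
$$
As $Ah_3\to0$, we obtain (b). \qed

For $w\in\I$, we have $\av{w\,v\cdot e}=\av{w\,v\cdot\nabla Y_A}$ because $Y_A-e\cdot x'$ is periodic. Letting $A\to\infty$, we get
\begin{equation}\label{noflux}
\av{w\,v\cdot e}=0\qquad\hbox{for all }w\in\I\hbox{ and all horizontal }e .
\end{equation}

\phys Seen from above, a fluid particle shuttles along one gradient line of $\Phi$. To travel, it has to diffuse from one line to another. This is easiest near a plume, where all the lines meet. Every length scale between $A^{-1/2}$ and $1$ contributes equally, which is the source of the logarithm.

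\section{Exchanges between the plumes and the floor}

In three dimensions, a bound in $H^1$ says nothing about the values of a function on a line. It does control the values on the floor $\{z=0\}$. The aim of this section is to show that the flow identifies the former with the latter.

Given a disc $\mathcal O\subset\R^2$, we measure functions by
$$
\nm F=\|F\|_{H^1(\mathcal O\times(0,\pi))}+\sup_\zeta\Big|A\int\zeta\,v\cdot\nabla F\,dx\Big| .
$$
The supremum is over Lipschitz functions $\zeta$ that vanish for $x'\notin\mathcal O$ and satisfy $\|\zeta\|_{L^\infty}+\|\nabla\zeta\|_{L^2}\leq1$. The disc is fixed, large enough to contain the charts and petals under discussion, and constants may depend on it. If $F\in\I$, then $\nm F$ does not depend on $A$. If $F\in C^2(\overline\Omega)$ and $\partial_zF=0$ on $\partial\Omega$, an integration by parts gives, with norms over $\mathcal O\times(0,\pi)$,
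\begin{equation}\label{norm}
\nm F\leq2\|F\|_{H^1}+\|LF\|_{L^1}.
\end{equation}

Fix a smooth nonincreasing function $\chi(h)$, equal to $1$ for $h\leq h_0/4$ and to $0$ for $h\geq h_0/2$. We define the floor averages
$$
\overline F_n(\theta)=-\int\chi'(h)F(h,\theta,0)\,dh,\qquad M_nF=\frac1{2\pi}\int_0^{2\pi}\overline F_n\,d\theta .
$$

\begin{proposition}\label{exchange}
For large $A$ there is a weight $\mu(h,z)$ satisfying
\begin{equation}\label{mass}
0\leq\mu\leq\frac\chi h,\qquad\iint\mu\,dh\,dz\leq CN,\qquad\iint_{\{h>h_2\}}\Big(\frac\chi h-\mu\Big)dh\,dz=o(1),
\end{equation}
such that, for every node $n$, every $a\in C^1(\mathbb S^1)$ and every $F\in H^1_{loc}(\overline\Omega)$,
\begin{equation}\label{key}
\Big|\frac1N\int a\mu F\dv-\pi\int a\overline F_n\,d\theta\Big|\leq C\|a\|_{C^1}N^{-5/8}\nm F .
\end{equation}
\end{proposition}

\pf Step 1. {\em An identity.} Let $\Theta(h,S)$ be smooth, with compact support in $0<h<h_0$, and $\Theta(h,0)=0$. Evaluate it at $S=W(z)$, and set
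$$
G=(z-\pi)\frac{\Theta_S}h,\qquad E=\frac{S\Theta_S}h-\Theta_h .
$$
We have $\B(z-\pi)=S$ and $\B(\Theta_S/h)=\partial_zE$, whence
$$
\B G=\Theta_h+\partial_z\big[(z-\pi)E\big].
$$
Both $W$ and $E$ vanish at $z=0,\pi$. Multiplying by $aF$ and integrating with respect to $dh\,d\theta\,dz$, we obtain
\begin{equation}\label{identity}
\int a\big[\Theta_hF-(z-\pi)EF_z\big]=-\int aG\,\B F .
\end{equation}

\noindent Step 2. {\em Choice of $\Theta$.} The term $E$ vanishes if $\Theta$ is a function of the first integral $hS$. Such a function varies too fast near the walls, so we regularise it. Define $\e$ by $\e^{1+1/m}=A^{-1}N^{-1/2}$, and put
$$
\sigma=S+\e,\qquad R=h\sigma .
$$
Let $\beta(R)=\beta_0(R/h_1)$, where $\beta_0$ is smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\Psi(R)=\int_0^R\beta(t)\,dt/t$. We take
$$
\Theta=\chi(h)\Theta^0,\qquad\Theta^0=\frac S\sigma\Psi(R),\qquad\mu=\chi\,\Theta^0_h=\frac\chi h\,\frac S\sigma\,\beta(R).
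$$
Then $\Theta_h=\mu+\chi'\Theta^0$ and $E=\chi E^0-\chi'\Theta^0$, with
\begin{equation}\label{EG}
E^0=\frac S\sigma\,\frac{\e\,(\Psi-\beta)(R)}R,\qquad G=\chi\,(z-\pi)\,\frac{\e\Psi(R)+S\beta(R)}{\sigma R}.
\end{equation}
In Appendix \ref{app:est} we check \eqref{mass} and the estimates
\begin{equation}\label{errors}
\begin{gathered}
\|\chi E^0\|_{L^2}\leq CN^{3/8},\qquad\|\chi'(\Theta^0-N)\|_{L^2}\leq C\ln N,\\
\|aG\|_{L^\infty}+\|\nabla(aG)\|_{L^2}\leq C\|a\|_{C^1}AN^{3/8}.
\end{gathered}
\end{equation}

\noindent Step 3. {\em Conclusion.} Identity \eqref{identity} now reads
$$
\int a\mu F+\int a\chi'\Theta^0\,\partial_z\big[(z-\pi)F\big]=\int a\chi(z-\pi)E^0F_z-\int aG\,\B F .
$$
By \eqref{B} and \eqref{errors}, the right-hand side is at most $C\|a\|_{C^1}N^{3/8}\nm F$ in absolute value. With an error of the same size, we may replace $\Theta^0$ by $N$ in the second term. That term then equals $-\pi N\int a\overline F_n\,d\theta$. Dividing by $N$ gives \eqref{key}. \qed

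The flow also equalises values along the floor.

\begin{lemma}\label{floor}
For every $g\in C^\infty_c(\R^2)$,
\begin{equation}\label{floor1}
\Big|\int F(x',0)\,\mathrm{div}(g\nabla\Phi)\,dx'\Big|\leq C_gA^{-1/6}\nm F .
\end{equation}
Let $P$ be a petal with ends $n$ and $\tilde n$, let $a$ be smooth and compactly supported in its arc at $n$, and define $\tilde a$ by $\tilde a\,|d\tilde\theta|=a\,|d\theta|$. Then
\begin{equation}\label{floor2}
\Big|\int a\overline F_n\,d\theta-\int\tilde a\overline F_{\tilde n}\,d\tilde\theta\Big|\leq C_aA^{-1/6}\nm F .
\end{equation}
\end{lemma}

\pf Let $t=A^{-1/(m+1)}$, so that $\sqrt t\leq A^{-1/6}$. Let $b(z)$ be smooth, equal to $1$ on $[0,t]$ and to $0$ on $[2t,\pi]$, with $|b^{(j)}|\leq Ct^{-j}$ for $j\leq2$. Set $\eta=-b'/W'$ and $\zeta=g(x')\eta(z)$. Then
$$
\mathrm{div}(\zeta v)=-b'\,\mathrm{div}(g\nabla\Phi)-g\Delta\Phi\,(W\eta)' .
$$
Multiplying by $F$ and integrating, we find
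$$
\int F(x',0)\,\mathrm{div}(g\nabla\Phi)\,dx'=-\int\zeta\,v\cdot\nabla F-\int\big(b\,\mathrm{div}(g\nabla\Phi)+g\Delta\Phi\,W\eta\big)F_z .
$$
The last bracket is bounded and supported in $\{z\leq2t\}$, so its $L^2$ norm is $O(\sqrt t)$. Since $|\eta|\leq Ct^{-m}$ and $|\eta'|\leq Ct^{-m-1}$, we also have $\|\zeta\|_{L^\infty}+\|\nabla\zeta\|_{L^2}\leq CA\sqrt t$. This proves \eqref{floor1}.

In $P$, use the coordinates $(\tau,\theta)$, where $\tau$ is the time of the gradient flow. If $dx'=J_P\,d\tau\,d\theta$, then
\begin{equation}\label{box}
\mathrm{div}(g\nabla\Phi)\,dx'=\partial_\tau(gJ_P)\,d\tau\,d\theta .
\end{equation}
The two measures that define the integrals in \eqref{floor2} are smooth, are compactly supported in $P$, and have the same marginal in $\theta$. Their difference is therefore of the form \eqref{box} with $g\in C^\infty_c(P)$, and \eqref{floor2} follows. \qed

\begin{corollary}\label{rigid}
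For any two nodes $n$, $\hat n$ and every $a\in C^1(\mathbb S^1)$,
$$
\Big|\int a\,(\overline F_n-M_{\hat n}F)\,d\theta\Big|\leq C\|a\|_{C^1}N^{-1/2}\nm F .
$$
\end{corollary}

\pf For $\hat n=n$, we may assume that $a$ has zero mean, say $a=j'$ with $\|j\|_{L^\infty}\leq C\|a\|_{C^1}$. By \eqref{mass} and \eqref{metric},
$$
\Big|\int a\mu F\Big|=\Big|\int j\mu F_\theta\Big|\leq\|j\|_{L^\infty}\Big(\int\mu\Big)^{1/2}\Big(\int\frac{F_\theta^2}h\Big)^{1/2}\leq C\|a\|_{C^1}\sqrt N\,\nm F ,
$$
and \eqref{key} gives the claim. Together with \eqref{floor2}, for some fixed $a$ of integral $1$, it shows that $|M_nF-M_{\tilde n}F|\leq CN^{-1/2}\nm F$ when $n$ and $\tilde n$ are the ends of a petal. We conclude along a chain of petals. \qed

\begin{corollary}\label{trace}
Every $w\in\I$ has a constant trace $w_0$ on the floor. Moreover, $N^{-1}\int a\mu w\dv\to\pi w_0\int a\,d\theta$ for all $a\in C^1(\mathbb S^1)$.
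\end{corollary}

\pf Since $\nm w$ does not depend on $A$, we may let $A\to\infty$. By \eqref{floor1} and \eqref{box}, in each petal the trace depends only on $\theta$, so it equals $\overline w_n(\theta)$. By Corollary \ref{rigid}, all the $\overline w_n$ equal the same constant. The limit follows from \eqref{key}. \qed

\phys The fluid in a plume has just swept a wall and is about to sweep the other one. What happens in the plumes is thus recorded on the floor, which plays the part of the road. The ceiling would do equally well.

\section{The effective diffusivity}

The next result says that a mean slope has a definite cost, and that this cost is paid near the plumes. For $0<\eta<h_0$, let $\mathcal T_\eta$ be the union of the tubes $\{h<\eta\}$.

\begin{proposition}\label{liminf}
Along a sequence $A\to\infty$, let $\psi_A\in C^2(\overline\Omega)$ satisfy $\partial_z\psi_A=0$ on $\partial\Omega$. Assume that $\psi_A-N^{-1/2}q_A\cdot x'$ is periodic, that $q_A\to q$, and that $\av{|\nabla\psi_A|^2}+\av{|L\psi_A|}$ is bounded. Let $w\in\I$ lie between two positive constants. Then, for every $\eta$,
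$$
\liminf_{A\to\infty}\ \av{w^2|\nabla\psi_A|^2{\bf 1}_{\mathcal T_\eta}}\geq w_0^2\,\kappa(q).
$$
\end{proposition}

\pf Pass to a subsequence that realises the lower limit, and along which the integral of $w^2|\nabla\psi_A|^2$ over the tube of each node $n$ converges to some $e_n$. Fix a node $\hat n$ and add a constant to $\psi_A$ so that $M_{\hat n}\psi_A=0$. By the Poincar\'e inequality and \eqref{norm}, $\nm{\psi_A}$ is bounded.

By Corollary \ref{rigid}, the functions $\sqrt N\,\overline{(\psi_A)}_n$ are bounded in the dual of $C^1(\mathbb S^1)$. Up to a subsequence, they converge to distributions $y_n$, and $y_{n+\gamma}=y_n+q\cdot\gamma$. By \eqref{floor2}, $y_n(\theta)=y_{\tilde n}(\tilde\theta)$ in each petal.

Let $j\in C^\infty(\mathbb S^1)$. Estimate \eqref{key} with $a=j'$ gives
$$
\pi\int j'y_n\,d\theta=-\lim_{A\to\infty}N^{-1/2}\int j\mu\,\partial_\theta\psi_A\dv .
$$
The region $\{h>\eta\}$ does not contribute to the limit. In $\{h<\eta\}$, we use the Cauchy--Schwarz inequality, \eqref{metric}, and Corollary \ref{trace} applied to $w^{-2}$:
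$$
\begin{aligned}
\pi^2\Big(\int j'y_n\Big)^2&\leq\limsup\Big(\frac1N\int j^2\mu w^{-2}\Big)\Big(\int_{\{h<\eta\}}\frac{w^2(\partial_\theta\psi_A)^2}h\Big)\\
&\leq\frac\pi{w_0^2}\Big(\int j^2\Big)\,2(1+C\sqrt\eta)\,e_n .
\end{aligned}
$$
Hence $y_n\in H^1$, the family $(y_n)$ belongs to $\mathcal Y_q$, and
$$
w_0^2\,\kappa(q)\leq\frac{w_0^2}{2|T|}\sum_n\int y_n'^2\leq\frac{1+C\sqrt\eta}{\pi|T|}\sum_ne_n .
$$
This is the claim, up to the factor $1+C\sqrt\eta$. The quantity to be bounded below is nondecreasing in $\eta$, so we remove the factor by using smaller and smaller tubes. \qed

\noindent{\sc Proof of Theorem \ref{main}: the effective diffusivity.} Multiply $LX=0$ by the periodic function $X-Y_A$. Since $v$ is incompressible and tangent to the walls,
$$
\av{\nabla X\cdot\nabla(X-Y_A)}=-A\av{(X-Y_A)\,v\cdot\nabla Y_A}.
$$
By Lemma \ref{test}(b), the right-hand side is at most $o(1)\av{|\nabla(X-Y_A)|^2}^{1/2}$. As $D_A(e)\geq1$, this gives $D_A(e)\leq(1+o(1))\av{|\nabla Y_A|^2}$. By Lemma \ref{test}(a), $\av{|\nabla Y_A|^2}\leq(\kappa(e)+\delta+o(1))N$, with $\delta>0$ arbitrary.

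For the lower bound, apply Proposition \ref{liminf} to $\psi_A=X/\sqrt N$ and $w=1$. The convergence is uniform in $e$ because $D_A$ is a quadratic form. \qed

\phys The profile $W$ does not appear in $\kappa$. To leading order, a passive tracer spreads equally fast between rigid walls and between stress-free walls, and only the angles of the pattern matter.

\section{Exponential solutions}\label{sec:exp}

The function $\Lambda$ in \eqref{Lambda} is concave, and $0\leq\Lambda(k)\leq k$. If $w=1$ on the floor and $k\geq1$, the trace inequality gives
$$
1\leq C\av{w^2+|w||\nabla w|}\leq Ck^{-1/2}\av{|\nabla w|^2+kw^2}.
$$
Thus $\Lambda(k)\to\infty$ as $k\to\infty$, and $\Lambda$ is an increasing bijection of $[0,\infty)$.

\begin{proposition}\label{dispersion}
As $A\to\infty$, locally uniformly in $q\in\R^2$,
$$
k_A(q/\sqrt N)\to K(q):=\Lambda^{-1}(\kappa(q)).
$$
\end{proposition}

\pf Fix a unit vector $e$. Consider a sequence $A\to\infty$ and numbers $\lambda_A\to\lambda\geq0$ such that $k_A:=k_A(\lambda_Ae/\sqrt N)$ has a finite limit $k$. Let $\phi$ solve \eqref{eig} with $p=\lambda_Ae/\sqrt N$. In Steps 1--3 we prove that $\Lambda(k)=\lambda^2\kappa(e)$.

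\medskip\noindent Step 1. {\em $\Lambda(k)\geq\lambda^2\kappa(e)$.}
The function $\psi=\ln\phi$ solves $L\psi+|\nabla\psi|^2=k_A$. Let $w\in\I$ lie between two positive constants. We multiply by $w^2$, and the drift term disappears by \eqref{noflux}:
\begin{equation}\label{picone}
k_A\av{w^2}=\av{w^2|\nabla\psi|^2-2w\nabla w\cdot\nabla\psi}.
\end{equation}
The choice $w=1$ shows that $k_A=\av{|\nabla\psi|^2}\geq0$, and then $\av{|L\psi|}\leq2k_A$. So Proposition \ref{liminf} applies, with $q=-\lambda e$. Outside $\mathcal T_\eta$, the integrand in \eqref{picone} is at least $-|\nabla w|^2$. Hence
$$
k\av{w^2}\geq w_0^2\lambda^2\kappa(e)-\av{|\nabla w|^2}-C\av{|\nabla w|^2{\bf 1}_{\mathcal T_\eta}}^{1/2},
$$
and we let $\eta\to0$. Given any $w\in\I$ with $w_0=1$, we apply the result to $\min(1,\max(w,\delta))$ and let $\delta\to0$.

\medskip\noindent Step 2. {\em An energy bound.}
Take $Y_A$ from Lemma \ref{test} and put $Z=\lambda_AN^{-1/2}Y_A$. The function $w=\phi e^Z$ is periodic, and we normalise it by $\av{w^2}=1$. Set
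$$
\mathcal E=\av{w^2+|\nabla w|^2+w^2|\nabla Z|^2}.
$$
In Appendix \ref{app:sup} we prove that
\begin{equation}\label{sup}
\|w\|_{L^\infty}^2\leq CN\mathcal E .
\end{equation}
Testing \eqref{eig} with $\varphi e^Z$ gives
\begin{equation}\label{weak}
\int(\nabla w-w\nabla Z)\cdot(\nabla\varphi+\varphi\nabla Z)+A\varphi\,(v\cdot\nabla w-w\,v\cdot\nabla Z)+k_A\varphi w=0 .
\end{equation}
Here $\varphi$ is Lipschitz, and either has bounded support or is periodic; in the second case we integrate over a period cell.

Take first $\varphi=w$. By Lemma \ref{test}(b) and \eqref{sup},
\begin{equation}\label{energy}
k_A+\av{|\nabla w|^2}=\av{w^2|\nabla Z|^2}+A\av{w^2v\cdot\nabla Z}=\av{w^2|\nabla Z|^2}+o(1)\mathcal E .
\end{equation}
Take next $\varphi=\zeta w$, with $\zeta$ as in the definition of $\nm\cdot$:
$$
\begin{aligned}
\frac A2\int\zeta\,v\cdot\nabla(w^2)={}&\int\zeta\big(Aw^2v\cdot\nabla Z-k_Aw^2-|\nabla w|^2+w^2|\nabla Z|^2\big)\\
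&-\int w\,\nabla\zeta\cdot(\nabla w-w\nabla Z).
\end{aligned}
$$
By Lemma \ref{test}(b) and \eqref{sup} again, each term is at most $C\sqrt N\mathcal E$ in absolute value. The same bound holds for the $H^1$ norm of $w^2$. Thus
\begin{equation}\label{w2}
\nm{w^2}\leq C\sqrt N\mathcal E .
\end{equation}

We now use Lemma \ref{test}(a) and \eqref{mass}. Since $h^{-1/2}\in L^{3/2}$ and $H^1\subset L^6$, they give
$$
\av{w^2|\nabla Z|^2}\leq\frac{\lambda_A^2}{2\pi|T|N}\sum_n\int\big(y_n'^2+o(1)\big)\mu w^2\dv+\frac{o(1)}N\|w\|_{L^\infty}^2+\frac CN\mathcal E .
$$
The last two terms are $o(1)\mathcal E$. We apply \eqref{key} to $F=w^2$. By \eqref{w2}, the error is $O(N^{-1/8})\mathcal E$, so
\begin{equation}\label{road}
\av{w^2|\nabla Z|^2}\leq\frac{\lambda_A^2}{2|T|}\sum_n\int y_n'^2\,\overline{(w^2)}_n\,d\theta+o(1)\mathcal E .
\end{equation}
By the trace inequality, the first term on the right is at most $\frac12\av{|\nabla w|^2}+C$. Together, \eqref{energy} and \eqref{road} show that $\mathcal E$ is bounded.

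\medskip\noindent Step 3. {\em $\Lambda(k)\leq\lambda^2\kappa(e)$.}
Along a subsequence, $w$ converges to some $\hat w$, weakly in $H^1$ and strongly in $L^2$, and its trace on the floor converges in $L^2$. In particular $\av{\hat w^2}=1$. For a fixed smooth $\varphi$, \eqref{weak} shows that $A\int\varphi\,v\cdot\nabla w$ is bounded. Hence $\hat w\in\I$, and its trace is a constant $\hat w_0$ by Corollary \ref{trace}. Passing to the limit in \eqref{energy} and \eqref{road}, we get
$$
\av{|\nabla\hat w|^2+k\hat w^2}\leq\lambda^2(\kappa(e)+\delta)\,\hat w_0^2 .
$$
If $\hat w_0$ were zero, $\hat w$ would be constant, hence zero, which is excluded. So $\hat w/\hat w_0$ is admissible in \eqref{Lambda}, and $\Lambda(k)\leq\lambda^2(\kappa(e)+\delta)$. We let $\delta\to0$.

\medskip\noindent Step 4. {\em Conclusion.}
Fix $\lambda>0$, and suppose that $k_A(\lambda e/\sqrt N)>K(\lambda e)+1$ along a sequence. By continuity, there are $\lambda_A\in(0,\lambda)$ with $k_A(\lambda_Ae/\sqrt N)=K(\lambda e)+1$. For a limit point $\hat\lambda\leq\lambda$ of $\lambda_A$, the previous steps give $K(\hat\lambda e)=K(\lambda e)+1$, which is impossible.

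So $k_A(\lambda e/\sqrt N)$ is bounded. It is nonnegative by Step 1, and its only limit point is $K(\lambda e)$. Finally, pointwise convergence of convex functions on $\R^2$ is locally uniform. \qed

\phys Consider a solution of the linearised equation proportional to $e^{-\alpha(x'\cdot e/\sqrt N-\tilde ct)}$, which moves at speed $\tilde c\sqrt N$. In the limit, it exists when
\begin{equation}\label{system}
\left\{
\begin{array}{rcl}
\kappa(e)\alpha^2&=&\Lambda(k)\\
\tilde c\,\alpha&=&f'(0)+k .
\end{array}
\right.
\end{equation}
The first equation belongs to the road: what diffusion brings along the floor equals the flux $\Lambda(k)$ released into the cells. The second belongs to the field, where heat is produced. This is the counterpart of the large-diffusion system in \cite[Section 7]{BRR}.

\section{The speed of fronts}

\noindent{\sc Proof of Theorem \ref{main}: the KPP speed.} By \eqref{FG},
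$$
\frac{c(A,e)}{\sqrt N}=\min_{\lambda>0}\frac{f'(0)+k_A(\lambda e/\sqrt N)}\lambda .
$$
The quotient is at least $f'(0)/\lambda$. Moreover, $k_A(\lambda e/\sqrt N)/\lambda$ is nondecreasing in $\lambda$, and its limit $K(\lambda e)/\lambda$ is at least $\lambda\kappa(e)$. For large $A$, the minimum is therefore attained in a compact subset of $(0,\infty)$ that does not depend on $A$ or $e$. By Proposition \ref{dispersion}, it converges uniformly in $e$ to $\min_\lambda(f'(0)+K(\lambda e))/\lambda$. The substitution $\lambda^2\kappa(e)=\Lambda(k)$ gives the stated formula. The limit is thus the least $\tilde c$ for which the two curves in \eqref{system} meet. \qed

\begin{remark}\label{strict}\rm
The limit is strictly larger than $2\sqrt{f'(0)\kappa(e)}$, the value obtained by replacing the flow with its effective diffusivity. It suffices to see that $\Lambda(k)<k$ for $k>0$. Formula \eqref{form} extends $h$ to a whole petal, where $\nabla\Phi\cdot\nabla h=h\Delta\Phi$, so that $hW(z)$ is constant along the flow. Multiply it by a nonnegative cut-off in $\theta$ and extend it periodically. This gives a Lipschitz $w\in\I$ with $w_0=0$ and $\av w>0$. Then test \eqref{Lambda} with $1-\delta w$, for small $\delta>0$.
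\end{remark}

\noindent{\sc Proof of Theorem \ref{main}: the order of the speed.} We have $f(u)\leq Cu(1-u)$, so the upper bound follows from part (iii) and the monotonicity of the speed in $f$.

For the lower bound, let $u$ be a front of speed $c=c(A,e)$ that increases in $t$. Write \eqref{eq} in the variables $(x'\cdot e-ct,x)$, multiply it by $1$ and by $u$, and integrate. This gives the classical identities (see \cite{BH,KR,Z2}), valid over any period cell:
\begin{equation}\label{burn}
\int_\R\av{f(u)}\,dt=1,\qquad\int_\R\av{|\nabla u|^2}\,dt=\int_\R\av{uf(u)}\,dt-\frac12\leq\frac12 .
\end{equation}

\noindent Step 1. {\em The floor heats up in bounded time.}
Fix a node $n$, and a period cell that contains its chart. The function $V(t)=M_nu(t,\cdot)$ increases from $0$ to $1$. By the trace and Poincar\'e inequalities, $\av{|u-V|}\leq C\av{|\nabla u|^2}^{1/2}$. Since $f$ is bounded and Lipschitz,
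$$
f(V)^2\leq C\av{f(u)}+C\av{|\nabla u|^2},
$$
and \eqref{burn} yields $\int f(V)^2dt\leq C$. Fix $u_*<a<b<1$ and shift time so that $V(0)=a$. Then $V(t_0)\geq b$ for some $t_0>0$ independent of $A$ and $e$.

\medskip\noindent Step 2. {\em The delay between neighbouring cells is $O(N^{-1/2})$.}
Set $F=\int_0^{t_0+1}u\,dt$. By \eqref{eq}, $LF$ is bounded, and by \eqref{burn}, $F$ is locally bounded in $H^1$. Hence $\nm F\leq C$ by \eqref{norm}.

Among the two generators of $\Gamma$ and their opposites, choose $\gamma$ with $\gamma\cdot e\geq1/C$. We have $u(t,x'+\gamma,z)=u(t-\gamma\cdot e/c,x',z)$. Let $\tau=\min(1,\gamma\cdot e/c)$. Since $V$ is increasing,
$$
\begin{aligned}
M_nF-M_{n+\gamma}F&\geq\int_0^{t_0+1}\big(V(t)-V(t-\tau)\big)dt\\
&=\int_{t_0+1-\tau}^{t_0+1}V\,dt-\int_{-\tau}^0V\,dt\geq(b-a)\tau .
\end{aligned}
$$
By Corollary \ref{rigid}, the left-hand side is at most $CN^{-1/2}$. For large $A$ this forces $\gamma\cdot e/c\leq CN^{-1/2}$, which is the desired bound. \qed

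\phys The reaction needs a time of order one to heat a cell. During that time, the road carries heat over a distance of order $\sqrt{\ln A}$. This is why ignition and KPP fronts obey the same law.

\section{Conclusion}

We have found the growth rate of front speeds in strong three-dimensional convection, for a class of patterns that contains squares and hexagons. It is $\sqrt{\ln A}$, far below the rate $A^{1/4}$ of rolls. The walls act as a road whose diffusivity is $\kappa\ln A$, where $\kappa$ is the conductivity of a network drawn on the pattern. For KPP reactions, two dispersion relations give the exact constant.

Two questions are not settled here. For reactions that are not of KPP type, we have not proved that $c(A,e)/\sqrt{\ln A}$ converges. Patterns with anisotropic extrema, such as elongated rectangles, are not covered. There the gradient lines are tangent to each other at the nodes, and we expect a different law.

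\appendix

\section{Estimates for the exchange identity}\label{app:est}

We prove \eqref{mass} and \eqref{errors}. Near the walls, $W$ is comparable to the $m$-th power of the distance. Therefore $|\{W\leq t\}|\leq Ct^{1/m}$, and
\begin{equation}\label{zint}
\int_0^\pi\frac{dz}\sigma\leq CN\e^{1/m-1},\qquad\int_0^\pi\Big(1+\frac{W'^2}{\sigma^2}\Big)\frac{dz}\sigma\leq C\e^{-1-1/m}.
\end{equation}

\noindent{\em The weight.} Clearly $0\leq\mu\leq\chi/h$, and $\mu=0$ for $h\leq h_1/C$. This gives the first two statements in \eqref{mass}. Next,
$$
\frac\chi h-\mu\leq\frac\chi h\Big(\frac\e\sigma+{\bf 1}_{\{W\leq2h_1/h\}}\Big).
$$
The integral of the right-hand side over $\{h>h_2\}$ is at most $CN^2\e^{1/m}+C(h_1/h_2)^{1/m}$, which tends to $0$.

\medskip\noindent{\em The terms $E^0$ and $G$.} Let $\omega(R)=R^{-1}(1+\ln(R/h_1)){\bf 1}_{\{R\geq h_1\}}$. Then
$$
\omega\leq\frac1{h_1},\qquad\int\omega^2dR\leq\frac C{h_1},\qquad\int\omega^2\frac{dR}R\leq\frac C{h_1^2}.
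$$
From \eqref{EG},
$$
|E^0|\leq\e\omega,\qquad|G|+|hG_h|\leq C\omega,\qquad|G_z|\leq C\omega\Big(1+\frac{|W'|}\sigma\Big).
$$
At fixed $z$ we have $dh=dR/\sigma$. Recall that $\e^{1+1/m}=A^{-1}N^{-1/2}$ and $h_1=A^{-1}N^{-1/4}$. Using \eqref{zint}, we obtain
$$
\|\chi E^0\|_{L^2}^2\leq\frac{CN\e^{1+1/m}}{h_1}=CN^{3/4},\qquad\|G_z\|_{L^2}^2\leq\frac C{h_1\e^{1+1/m}}=CA^2N^{3/4}.
$$
By \eqref{metric}, the square of the horizontal gradient of $aG$ is at most $C\|a\|_{C^1}^2\omega^2/h$. Its integral is thus at most $C\|a\|_{C^1}^2h_1^{-2}=C\|a\|_{C^1}^2A^2N^{1/2}$. Finally, $|G|\leq C/h_1=CAN^{1/4}$.

\medskip\noindent{\em The term $\Theta^0$.} On the support of $\chi'$, we have $R\geq h_0\e/4\geq2h_1$ for large $A$. There $\Psi(R)=N+\frac14\ln N+\ln\sigma+O(1)$, so that
$$
|\Theta^0-N|\leq C\Big(\ln N+|\ln W|+\frac{N\e}\sigma\Big).
$$
The function $\ln W$ is square integrable, and $\int(N\e/\sigma)^2dz\leq CN^3\e^{1/m}\to0$. This completes the proof of \eqref{errors}.

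\section{The uniform bound for exponential solutions}\label{app:sup}

We prove \eqref{sup}. Extend $\phi$ and $w$ to $\R^3$ by even reflections across the walls. Then $\phi$ is a positive strong solution of $L\phi=k_A\phi$, with a reflected drift bounded by $CA$, and $0\leq k_A\leq C$.

Let $w$ attain its maximum at a point $x_0$ of a fixed period cell. Since $L\phi\geq0$, the maximum principle shows that the component of $\{\phi>\phi(x_0)/2\}$ containing $x_0$ is unbounded. It therefore contains a curve that joins $x_0$ to $\partial B_1(x_0)$ within $\overline{B_1(x_0)}$. After dilation by the factor $A$, the equation has bounded coefficients, so the Harnack inequality holds with a fixed constant on balls of radius $1/A$. As $Z$ is locally bounded uniformly in $A$, we infer that $w\geq\|w\|_{L^\infty}/C$ within distance $1/A$ of the curve.

Along the curve, some coordinate $x_i$ covers an interval of length at least $1/2$. For each $t$ in this interval, the plane $\{x_i=t\}$ contains a disc of radius $1/A$ on which $w\geq\|w\|_{L^\infty}/C$. In two dimensions, the squared mean of a function over such a disc is at most $C\ln A$ times its squared $H^1$ norm over the concentric unit disc. Hence
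$$
\|w\|_{L^\infty}^2\leq CN\int_{\{x_i=t\}\cap B_2(x_0)}\big(w^2+|\nabla w|^2\big).
$$
Integrating in $t$ gives \eqref{sup}.

\end{document}
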